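# Standard adaptive finite element methods are instance optimal for every bulk parameter and every stable penalty

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the loop SOLVE–ESTIMATE–MARK–REFINE with Dörfler marking and newest vertex bisection is instance optimal. Up to a constant factor, each mesh it produces is as small as any bisection mesh with the same total error. This holds for every bulk parameter in $(0,1)$. It covers conforming and symmetric interior penalty methods for second-order problems in any dimension, and $C^0$ interior penalty and hybridizable $C^0$ discontinuous Galerkin methods for Kirchhoff plates. Penalty parameters need only be bounded and make the method uniformly stable. The proof rests on a locality estimate for the error indicators on a single mesh.

## 1. Introduction

An adaptive method is *rate optimal* if it attains every algebraic rate that the best meshes attain. It is *instance optimal* if each of its meshes competes, up to constants, with every mesh of comparable size. The second property implies the first and involves no approximation class.

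### Best previous results

**Dörfler marking.** Rate optimality for a sufficiently small bulk parameter $\theta$ is due to Stevenson [S07] and Cascón, Kreuzer, Nochetto and Siebert [CKNS]. The axioms of adaptivity [CFPP] alone cannot remove this restriction [DK]. Diening and Storn [DS] recently proved rate optimality for all $\theta<1$, for conforming elements and the Poisson problem.

**Instance optimality.** For methods without coarsening, this is known for a *modified* maximum strategy in two dimensions, by Diening, Kreuzer and Stevenson [DKS], with extensions in [KS, IP]. Li [L] proved rate optimality of standard maximum marking in any dimension, when refinement creates vertices inside faces.

**Stabilized methods.** Bonito and Nochetto [BN] proved rate optimality of the interior penalty method for small $\theta$ and sufficiently large penalty. For all stable penalties, contraction is known for weakly penalized variants [GG]. For the standard methods, only convergence without a rate is known [KG, DGK]. For hybridizable methods, Cockburn, Nochetto and Zhang [CNZ] proved contraction when the stabilization parameter times the initial mesh size is small. Under the same condition and for small $\theta$, Sun and Huang [SH] proved rate optimality for Kirchhoff plates, building on [HHX].

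### What is new

Theorem 1 proves linear convergence and instance optimality of standard Dörfler marking, with no smallness or largeness condition beyond stability. To our knowledge:

- Instance optimality of Dörfler marking is new even for linear elements, the two-dimensional Poisson problem and small $\theta$.
- For the stabilized methods, even linear convergence and rate optimality are new in this range of parameters.

Theorem 2 also upgrades Li's theorem for linear elements to instance optimality in every dimension.

The proof of Theorem 1 never compares discrete solutions on different meshes. We show that, up to an arbitrarily small remainder, indicators are bounded by nearby *local best approximation errors* of the exact solution (Theorem 3). A counting argument then charges the marked elements to the bisections of an arbitrary competing mesh, using each bisection boundedly often.

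Several ideas are borrowed. Localization of best errors is due to Veeser [V]. The use of moment-preserving liftings follows Veeser and Zanotti [VZ]. Smooth atoms and their almost orthogonality are classical [FJ]. Estimate (4.2) is a localized form of the estimator concentration of [DS], and (4.3) is related to the lower diamond estimate of [DKS].

We assume piecewise constant coefficients, $L^2$ loads and exact solves. Nonsymmetric penalty methods and the lowest-order case $k=1$ of [SH] are not covered.

## 2. Setting and main results

### Meshes and notation

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain with a conforming simplicial mesh $\mathcal T_0$. Let $\mathbb K$ be the forest of all closed simplices generated from $\mathcal T_0$ by newest vertex bisection, and let $\mathbb T$ be the set of conforming refinements. These simplices are uniformly shape regular. Put $h_K=|K|^{1/d}$.

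REFINE bisects each marked simplex once, or for a fixed number of generations, and restores conformity. We label $\mathcal T_0$ so that the closure estimate [BDD, S08, DGS] holds:

$$\#\mathcal T_\ell-\#\mathcal T_0\lesssim\sum_{j<\ell}\#\mathcal M_j .\tag{2.1}$$

Here $\mathcal M_j\subset\mathcal T_j$ are the marked sets.

The patch $\omega_K$ is the set, or the union, of the elements touching $K$. For numbers $b_K$ and a set $\mathcal S$ of elements, write $b(\mathcal S)=(\sum_{K\in\mathcal S}b_K^2)^{1/2}$, and similarly $b(v;\mathcal S)$ for numbers $b_K(v)$. We write $\|\cdot\|_G$ for the $L^2(G)$ norm and $|v|_{i,G}=\|D^iv\|_G$, omitting $G=\Omega$.

Let $\mathbb P_k(\mathcal T)$ be the broken polynomials of degree at most $k$, and $S^k_0(\mathcal T)=\mathbb P_k(\mathcal T)\cap H^1_0(\Omega)$. The $L^2$ projection onto $\mathbb P_k(\mathcal T)$ is $\Pi^k$, with $\Pi^{-1}=0$.

Each face $F$ has diameter $h_F$ and a unit normal $n=n_F$, outward on $\partial\Omega$. The jump $[\cdot]$ is the trace from the element for which $n$ is outward, minus the other trace. The mean is $\{\cdot\}$. On $\partial\Omega$ both denote the trace.

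### The problem

Let $m\in\{1,2\}$, $V=H^m_0(\Omega)$ and $f\in L^2(\Omega)$. Let $\mathsf A$ be symmetric, positive definite and constant on each element of $\mathcal T_0$. It acts on vectors if $m=1$ and on symmetric matrices if $m=2$. The solution $u\in V$ satisfies

$$a(u,v):=(\mathsf AD^mu,D^mv)=(f,v)\qquad(v\in V).$$

Let $a_{\rm pw}$ be the elementwise form and $\mathcal L$ the elementwise differential operator. Put $\sigma_n(v)=n\cdot\mathsf A\nabla v$ if $m=1$, and $\sigma_n(v)=n\cdot(\mathsf AD^2v)n$ if $m=2$. For a method of degree $k$, put

$$\mathrm{osc}_K=h_K^m\|f-\Pi^{k-2m+1}f\|_K .$$

### The methods

- **(A) Conforming:** $m=1$, $k\ge1$, $X_{\mathcal T}=S^k_0(\mathcal T)$.
- **(B) Symmetric interior penalty:** $m=1$, $k\ge1$, $X_{\mathcal T}=\mathbb P_k(\mathcal T)$.
- **(C) $C^0$ interior penalty:** $m=d=2$, $k\ge2$, $X_{\mathcal T}=S^k_0(\mathcal T)$.

In these cases $y_{\mathcal T}\in X_{\mathcal T}$ solves $B(y_{\mathcal T},y')=(f,y')$ for all $y'\in X_{\mathcal T}$, where

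$$B(y,y')=a_{\rm pw}(y,y')-\sum_F\int_F\Big(\{\sigma_n(y)\}[\partial_n^{m-1}y']+\{\sigma_n(y')\}[\partial_n^{m-1}y]\Big)+\mathrm{pen}(y,y'),$$

$$\mathrm{pen}(y,y')=\sum_F\frac{\nu_F}{h_F}\int_F[\partial_n^{m-1}y][\partial_n^{m-1}y'].$$

Put $\mathsf j_K(y)=h_K^{-1/2}\|[\partial_n^{m-1}y]\|_{\partial K}$. Our only assumption on the penalties is uniform stability: for fixed $\bar\nu$ and $\alpha>0$,

$$0\le\nu_F\le\bar\nu,\qquad B(y,y)\ge\alpha\big(a_{\rm pw}(y,y)+\mathsf j(y;\mathcal T)^2\big)\quad(y\in X_{\mathcal T}).\tag{2.2}$$

The indicators and the total error are

$$\eta_{\mathcal T}(K)^2=h_K^{2m}\|f-\mathcal Ly_{\mathcal T}\|_K^2+h_K\|[\sigma_n(y_{\mathcal T})]\|^2_{\partial K\setminus\partial\Omega}+\mathsf j_K(y_{\mathcal T})^2,$$

$$\mathcal E(\mathcal T)^2=\sum_K\big(|u-y_{\mathcal T}|_{m,K}^2+\mathsf j_K(y_{\mathcal T})^2+\mathrm{osc}_K^2\big).$$

The fourth method is that of [SH].

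- **(D) Hybridizable $C^0$ discontinuous Galerkin:** $m=d=2$, $k\ge2$, with stabilization parameter $\xi_K=C_0h_K^\gamma$ for any $C_0\ge0$ and $\gamma\ge-1$.

Let $\hat X_{\mathcal T}$ consist of the pairs $\hat y=(y,\mu)$ with $y\in S_0^k(\mathcal T)$, $\mu|_F\in\mathbb P_{k-1}(F)$ and $\mu|_{\partial\Omega}=0$. Let $n_K$ be the outward normal of $K$. Define the symmetric matrix field $\mathsf H\hat y$ of degree $k-1$ by

$$\int_K\mathsf H\hat y:Q=\int_KD^2y:Q+\int_{\partial K}(n_K\cdot Qn)(\mu-\partial_ny)\tag{2.3}$$

for all symmetric $Q$ of degree $k-1$. The solution $\hat y_{\mathcal T}$ satisfies

$$(\mathsf A\mathsf H\hat y_{\mathcal T},\mathsf H\hat y')+\mathrm{stab}(\hat y_{\mathcal T},\hat y')=(f,y')\qquad(\hat y'\in\hat X_{\mathcal T}),\tag{2.4}$$

where $\mathrm{stab}(\hat y,\hat y')=\sum_K\xi_K\int_{\partial K}(\mu-\partial_ny)(\mu'-\partial_ny')$.

This is the scheme of [SH] after elimination of the bending moment $-\mathsf A\mathsf H_{\mathcal T}$, where $\mathsf H_{\mathcal T}=\mathsf H\hat y_{\mathcal T}$. For $C_0=0$ it is the Hellan–Herrmann–Johnson method. With $t$ the edge tangent and rot acting by rows, put

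$$\zeta_K(\hat y)^2=h_K^2\|\operatorname{rot}\mathsf H\hat y\|_K^2+h_K\|[(\mathsf H\hat y)t]\|_{\partial K}^2 .$$

We use the indicators and, up to equivalent norms, the total error of [SH]:

$$\eta_{\mathcal T}(K)^2=\zeta_K(\hat y_{\mathcal T})^2+h_K\xi_K\|(1-\Pi^{k-2})\mathsf H_{\mathcal T}\|_K^2+\mathrm{osc}_K^2,$$

$$\mathcal E(\mathcal T)^2=\sum_K\big(\|D^2u-\mathsf H_{\mathcal T}\|_K^2+h_K\xi_K\|(1-\Pi^{k-2})\mathsf H_{\mathcal T}\|_K^2+\mathrm{osc}_K^2\big).$$

### Results

Write $\eta_\ell=\eta_{\mathcal T_\ell}$. Dörfler marking selects $\mathcal M_\ell\subset\mathcal T_\ell$, of minimal cardinality up to a fixed factor, such that

$$\eta_\ell(\mathcal M_\ell)^2\ge\theta\,\eta_\ell(\mathcal T_\ell)^2 .$$

Under any marking rule, nothing is marked if the estimator vanishes.

Constants may depend on $\mathcal T_0$, $\mathsf A$, $k$ and the fixed parameters of the method and the algorithm. They never depend on $f$ or on the current mesh.

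**Theorem 1.** *For each of (A)–(D) and every $\theta\in(0,1)$, there are $C<\infty$ and $q<1$ such that, for all $\ell,j\ge0$ and all $\mathcal T_*\in\mathbb T$:*

1. $\mathcal E(\mathcal T_{\ell+j})\le Cq^j\,\mathcal E(\mathcal T_\ell)$.
2. *If $C(\#\mathcal T_*-\#\mathcal T_0)\le\#\mathcal T_\ell-\#\mathcal T_0$, then $\mathcal E(\mathcal T_\ell)\le C\,\mathcal E(\mathcal T_*)$.*
3. *If $\mathcal E(\mathcal T_*)\le\mathcal E(\mathcal T_\ell)$, then $\#\mathcal T_\ell\le C\,\#\mathcal T_*$.*

Part 2 is instance optimality in the sense of [DKS].

**Theorem 2.** *Let $\vartheta\in(0,1]$, and mark instead all $K$ with $\eta_\ell(K)\ge\vartheta\max_{K'}\eta_\ell(K')$. Part 2 of Theorem 1 holds whenever*

$$\sum_{j\ge i}\eta_j(\mathcal M_j)^2\lesssim\eta_i(\mathcal T_i)^2\qquad(i\ge0).\tag{2.5}$$

*In particular, it holds for the Poisson problem with conforming linear elements in any dimension, if REFINE creates a vertex inside each face of each marked simplex.*

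In the latter setting, (2.5) follows by summing the known discrete efficiency estimate [L, §§2 and 4]

$$\eta_j(\mathcal M_j)^2\lesssim G_j-G_{j+1},\qquad G_j=|u-y_{\mathcal T_j}|_1^2+\sum_{K\in\mathcal T_j}h_K^2\|f\|_K^2\lesssim\eta_j(\mathcal T_j)^2 .$$

## 3. Local best errors and the locality estimate

For $l\ge m$, let $\pi_K^lv\in\mathbb P_l$ minimize $|v-\pi|_{m,K}$. Normalize it so that all derivatives of $g=v-\pi^l_Kv$ of order less than $m$ have mean zero on $K$. Then $\pi_K^l$ is a linear projection. Define a strong and a weak local error by

$$\beta^l_K(v)=|g|_{m,K},\qquad w^l_K(v)^2=h_K^{-1}|g|_{m-1,K}\,|g|_{m,K}.$$

The *split* of $K$ is its division into $d+1$ simplices with a common vertex at the barycenter. Let $F$ be any face of the split, including the faces of $K$. Poincaré's inequality and the trace inequality $\|\psi\|_F^2\lesssim h_K^{-1}\|\psi\|_K^2+\|\psi\|_K|\psi|_{1,K}$ give

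$$h_K^{i-m}|g|_{i,K}+h_K^{i-m+1/2}\|D^ig\|_F\lesssim w^l_K(v)\lesssim\beta^l_K(v)\qquad(i<m).\tag{3.1}$$

If $m=d=2$, the Sobolev inequality on an edge also gives $|g(z)|\lesssim h_Kw_K^l(v)$ at each vertex $z$.

For (A)–(C), set $p=k$ and omit all terms containing $\tau_K$. For (D), set $p=k+1$ and $\tau_K=h_K\xi_K$. These weights are bounded and do not increase under bisection. Define

$$\beta_K(v)^2=\beta_K^p(v)^2+\tau_K\beta_K^{p-1}(v)^2,\qquad e_K^2=\beta_K(u)^2+\mathrm{osc}_K^2,\qquad E(\mathcal T)=e(\mathcal T),$$

$$w_K^2=w_K^p(u)^2+\tau_Kw_K^{p-1}(u)^2+\mathrm{osc}_K^2 .$$

The numbers $w_K\lesssim e_K$ depend on the simplex $K$, but not on the mesh containing it. By restricting polynomials, we obtain

$$e(\mathcal S)\le e_K\quad\text{for each family }\mathcal S\subset\mathbb K\text{ of nonoverlapping subsimplices of }K.\tag{3.2}$$

In particular, $E$ does not increase under refinement.

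Let $x_K$ be the barycenter of $K$, and identify $K$ with $(x_K,h_K)\in\mathbb R^d\times(0,\infty)$. On this half-space put

$$\delta\big((x,r),(y,s)\big)=\frac{(|x-y|+r+s)^2}{rs}.$$

This function is symmetric, and $\delta(X,X)=4$. The inequality $(A+s)(B+s)\ge s(A+B)$ for $A,B\ge0$ gives

$$\delta(X,Z)\le\delta(X,Y)\,\delta(Y,Z).\tag{3.3}$$

If $\delta(K,K')\le R$, then $K'$ belongs to one of boundedly many generations and $|x_K-x_{K'}|\le Rh_K$. Simplices of one generation do not overlap. Hence there is a number $n_R$ such that

$$\#\{K'\in\mathbb K:\delta(K,K')\le R\}\le n_R\qquad(K\in\mathbb K).\tag{3.4}$$

Note that this counts simplices in the whole forest. For $\mathcal M\subset\mathcal T$ and $R\ge4$, put

$$N_R(\mathcal M)=\{K\in\mathcal T:\delta(K,K')\le R\text{ for some }K'\in\mathcal M\}.$$

**Theorem 3 (locality).** *Each of (A)–(D) satisfies $E(\mathcal T)\lesssim\mathcal E(\mathcal T)\lesssim\eta_{\mathcal T}(\mathcal T)$. Moreover, there is a constant $C$ such that for every $\varepsilon>0$ there is $R$ with*

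$$\eta_{\mathcal T}(\mathcal M)\le\varepsilon E(\mathcal T)+C\,w\big(N_R(\mathcal M)\big)\qquad(\mathcal T\in\mathbb T,\ \mathcal M\subset\mathcal T).\tag{3.5}$$

Taking $\mathcal M=\mathcal T$ shows that $E(\mathcal T)\eqsim\mathcal E(\mathcal T)\eqsim\eta_{\mathcal T}(\mathcal T)$. We prove Theorem 3 in Sections 5–7.

The reason for using the weak error is that a bounded number of bisections detects it.

**Lemma 4.** *For every $\varepsilon>0$ there are numbers $\Delta_K\ge0$ and a constant $C_\varepsilon$ such that*

$$w_K^2\le\varepsilon e_K^2+C_\varepsilon\Delta_K,\qquad\sum_{K'\in\mathbb K,\ K'\subset K}\Delta_{K'}\le C_\varepsilon e_K^2\qquad(K\in\mathbb K).$$

*Proof.* Let $\mathcal D_n(K)$ be the set of $n$th generation descendants of $K$. For an $n$ to be chosen, put $\Delta_K=e_K^2-e(\mathcal D_n(K))^2$. Telescoping over generations and using (3.2) bounds the sum in the statement by $ne_K^2$.

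Let $\Pi_*$ be the $L^2$ projection onto piecewise constants on $\mathcal D_n(K)$, and let $g=u-\pi_K^lu$. Since $l\ge m$, the space $D^m\mathbb P_l$ contains all constant symmetric tensors. Pythagoras' theorem therefore gives

$$\|\Pi_*D^mg\|_K^2\le\beta_K^l(u)^2-\beta^l(u;\mathcal D_n(K))^2=:\Delta_K^l .$$

Each component $\psi$ of $D^{m-1}g$ has mean zero. So $\psi=\operatorname{div}\Psi$ for some $\Psi\in H^1_0(K)^d$ with $|\Psi|_{1,K}\lesssim\|\psi\|_K$. Then

$$\|\psi\|_K^2=-(\Pi_*\nabla\psi,\Psi)_K-(\nabla\psi,\Psi-\Pi_*\Psi)_K\lesssim h_K\big(\|\Pi_*\nabla\psi\|_K+2^{-n/d}|\psi|_{1,K}\big)\|\psi\|_K .$$

Consequently

$$w_K^l(u)^2\lesssim\big((\Delta_K^l)^{1/2}+2^{-n/d}\beta_K^l(u)\big)\beta_K^l(u).$$

Since $\tau$ does not increase under bisection,

$$\Delta_K\ge\Delta_K^p+\tau_K\Delta_K^{p-1}+(1-2^{-2mn/d})\,\mathrm{osc}_K^2 .$$

Choose $n$ large and apply Young's inequality. ∎

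## 4. Proof of Theorems 1 and 2 from Theorem 3

Write $E_j=E(\mathcal T_j)$.

**Step 1: linear convergence for Dörfler marking.** The marking criterion gives $E_j\lesssim\eta_j(\mathcal M_j)$. Apply (3.5) and then Lemma 4, each with $\varepsilon$ small enough to absorb its term. For a fixed $R$, this yields

$$E_j^2\lesssim\sum_{K\in N_R(\mathcal M_j)}\Delta_K .$$

Marked simplices are bisected, so the sets $\mathcal M_j\subset\mathbb K$ are pairwise disjoint. By (3.4), a given $K$ lies in $N_R(\mathcal M_j)$ for at most $n_R$ indices $j$. For $j\ge i$, each element of $\mathcal T_j$ lies in an element of $\mathcal T_i$. Lemma 4 thus gives

$$\sum_{j\ge i}E_j^2\le C_1E_i^2 .\tag{4.1}$$

The tails of this series contract by the factor $1-1/C_1$. This proves part 1 of Theorem 1. It also proves (2.5) for Dörfler marking.

From now on we treat both marking rules, taking $\theta=1/2$ for maximum marking.

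**Step 2: concentration.** There are $R$ and $\kappa\in(0,1)$ such that, for all $\mathcal S\subset\mathcal T\in\mathbb T$,

$$e(\mathcal T\setminus\mathcal S)\le2\kappa E(\mathcal T)\quad\Longrightarrow\quad\eta_{\mathcal T}(N_R(\mathcal S))^2\ge\theta\,\eta_{\mathcal T}(\mathcal T)^2 .\tag{4.2}$$

Indeed, let $\mathcal M=\mathcal T\setminus N_R(\mathcal S)$. By symmetry of $\delta$, the set $N_R(\mathcal M)$ misses $\mathcal S$. Hence (3.5) gives $\eta_{\mathcal T}(\mathcal M)\lesssim(\varepsilon+\kappa)\eta_{\mathcal T}(\mathcal T)$. Choose $\varepsilon$ and $\kappa$ so that the factor is at most $\sqrt{1-\theta}$.

**Step 3: charging marked elements to a competitor.** Fix $\mathcal T_*\in\mathbb T$. Let $\mathcal B\subset\mathbb K$ be the set of simplices bisected in producing $\mathcal T_*$, so that $\#\mathcal B=\#\mathcal T_*-\#\mathcal T_0$. Put

$$\mathcal J=\{j:E_j>0,\ E(\mathcal T_*)\le\kappa E_j\},$$

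$$\mathcal S_j=\{K\in\mathcal T_j\cap\mathcal B:\ K\notin\mathcal T_i\text{ whenever }E_i\le\kappa E_j\}\qquad(j\in\mathcal J).$$

Every element of $\mathcal T_j\setminus\mathcal B$ lies in an element of $\mathcal T_*$. So $e(\mathcal T_j\setminus\mathcal B)\le E(\mathcal T_*)$ by (3.2). Any other element of $\mathcal T_j\setminus\mathcal S_j$ belongs to the first mesh $\mathcal T_i$ with $E_i\le\kappa E_j$. Therefore

$$e(\mathcal T_j\setminus\mathcal S_j)^2\le2\kappa^2E_j^2 .\tag{4.3}$$

By (4.2), the set $N_R(\mathcal S_j)$ satisfies the Dörfler criterion. It has at most $n_R\#\mathcal S_j$ elements. It follows that

$$\#\mathcal M_j\lesssim\#\mathcal S_j\,\frac{\eta_j(\mathcal M_j)^2}{E_j^2}.\tag{4.4}$$

For Dörfler marking, this uses minimality and $E_j\lesssim\eta_j(\mathcal M_j)$. For maximum marking, combine

$$E_j^2\lesssim\#\mathcal S_j\max_K\eta_j(K)^2\quad\text{with}\quad\vartheta^2\,\#\mathcal M_j\max_K\eta_j(K)^2\le\eta_j(\mathcal M_j)^2 .$$

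For $n\in\mathbb Z$, put

$$\mathcal J_n=\{j\in\mathcal J:\kappa^{n+1}<E_j\le\kappa^n\},\qquad\mathcal B_n=\bigcup_{j\in\mathcal J_n}\mathcal S_j .$$

Apply (2.5) at the first index of $\mathcal J_n$. With (4.4), this gives $\sum_{j\in\mathcal J_n}\#\mathcal M_j\lesssim\#\mathcal B_n$.

If $j\in\mathcal J_n$, $i\in\mathcal J_{n'}$ and $n'\ge n+2$, then $E_i\le\kappa E_j$. In that case $\mathcal S_j\cap\mathcal T_i=\emptyset$ by definition. So each simplex belongs to at most two of the sets $\mathcal B_n$, and

$$\sum_{j\in\mathcal J}\#\mathcal M_j\lesssim\#\mathcal T_*-\#\mathcal T_0 .\tag{4.5}$$

**Step 4: conclusion.** Suppose that $E(\mathcal T_*)<\kappa E_\ell$. Then $\mathcal T_*\ne\mathcal T_0$, and all $j\le\ell$ belong to $\mathcal J$. By (2.1) and (4.5),

$$\#\mathcal T_\ell-\#\mathcal T_0\le C_2(\#\mathcal T_*-\#\mathcal T_0).$$

For $C>C_2$, this contradicts the hypothesis of part 2. That proves part 2 and Theorem 2.

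Under the hypothesis of part 3, linear convergence gives a fixed $\ell_0$ such that $E(\mathcal T_*)\le\kappa E_j$ for all $j\le\ell-\ell_0$. Put $A_i=\#\mathcal T_0+\sum_{j<i}\#\mathcal M_j$. Nothing is marked when $E_j=0$, so (4.5) gives $A_{\max(\ell-\ell_0,0)}\lesssim\#\mathcal T_*$. Also $A_{i+1}\le A_i+\#\mathcal T_i\lesssim A_i$ by (2.1). Hence $\#\mathcal T_\ell\lesssim A_\ell\lesssim\#\mathcal T_*$. ∎

## 5. A splitting lemma

Let $\Gamma=\bigcup_{K\in\mathcal T_0}\partial K$. For $K\in\mathcal T$, define the *roughness* seminorm

$$\rho_K(v)=\begin{cases}\min_{\pi\in\mathbb P_m}|v-\pi|_{m,\omega_K}&\text{if }\omega_K\cap\Gamma=\emptyset,\\ |v|_{m,\omega_K}&\text{otherwise.}\end{cases}$$

For $l\ge m$ we have

$$\beta^l(v;\omega_K)\le\rho_K(v),\qquad\beta(v;\omega_K)\lesssim\rho_K(v),\qquad\rho(v;\mathcal T)\lesssim|v|_m.\tag{5.1}$$

The next lemma provides a cutoff in position and scale together.

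**Lemma 5.** *For every $\varepsilon>0$ there is $R$ with the following property. Given $\mathcal T\in\mathbb T$, $\emptyset\ne\mathcal M\subset\mathcal T$ and $v\in V$, there are a set $\mathcal S$ with $\mathcal M\subset\mathcal S\subset N_R(\mathcal M)$ and a splitting $v=v'+v''$ in $V$ such that*

$$|v'|_m\le C|v|_m,\qquad|a(v',v'')|\le\varepsilon|v|_m^2,\qquad\rho(v';\mathcal T\setminus\mathcal S)+\rho(v'';\mathcal S)\le\varepsilon|v|_m .$$

*The constant $C$ is independent of $\varepsilon$.*

*Proof.* **Step 1: atoms.** Extend $v$ by zero. Choose a smooth $\varphi$ supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,m$. Put $\varphi_j=2^{jd}\varphi(2^j\cdot)$.

Let $\varrho(x)=\operatorname{dist}(x,\mathbb R^d\setminus\Omega)$. Choose $\chi_j\in C_c^\infty(\Omega)$ with $\chi_j=1$ where $\varrho\ge2^{-j}$ and $|D^i\chi_j|\lesssim2^{ij}$ for each $i\ge0$. Set $g_0=\chi_0(\varphi_0*v)$ and

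$$g_j=\chi_j\big((\varphi_j-\varphi_{j-1})*v\big)+(\chi_j-\chi_{j-1})(\varphi_{j-1}*v)\qquad(j\ge1).$$

The series $\sum_jg_j$ telescopes to $v$ in $L^2$. We claim that, for every fixed $i\ge0$,

$$\sum_j2^{2j(m-i)}|g_j|_i^2\lesssim|v|_m^2 .\tag{5.2}$$

For $g_0$, use Friedrichs' inequality. For the first term of $g_j$, use Leibniz' rule and Plancherel's theorem: $\hat\varphi(\xi)-\hat\varphi(2\xi)$ is rapidly decreasing and is $O(|\xi|^{m+1})$ at zero. The $i$th derivatives of the second term have norm $\lesssim2^{ij}\|v\|_{\{\varrho\le2^{2-j}\}}$. Hardy's inequality on Lipschitz domains gives

$$\sum_j2^{2jm}\|v\|^2_{\{\varrho\le2^{2-j}\}}\lesssim\|v/\varrho^m\|^2\lesssim|v|_m^2,$$

which proves (5.2).

Multiply $g_j$ by a smooth partition of unity, scaled to the grid $2^{-j}\mathbb Z^d$, and discard zero pieces. This gives atoms $v_\lambda\in C_c^\infty(\Omega)$, $\lambda\in\Lambda$. Each has a size $h_\lambda=2^{-j}$ and is supported in a cube $Q_\lambda$ of side $2h_\lambda$ centered at a grid point. The scaled Sobolev embedding and (5.2) give numbers $c_\lambda\ge0$ with

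$$\|D^iv_\lambda\|_{L^\infty}\le c_\lambda h_\lambda^{m-i-d/2}\quad(i\le m+1),\qquad c(\Lambda)\lesssim|v|_m .\tag{5.3}$$

As before, $c(U)^2=\sum_{\lambda\in U}c_\lambda^2$.

**Step 2: interactions between atoms.** Write $\lambda\to_n\mu$ if $Q_\lambda\cap Q_\mu\ne\emptyset$ and $h_\mu=2^{-n}h_\lambda$, where $n\ge0$. Then (5.3) gives

$$|a(v_\lambda,v_\mu)|\lesssim2^{-nd/2}c_\lambda c_\mu .$$

If $Q_\mu$ misses $\Gamma$, we gain a further factor $2^{-n}$, because $\mathsf A$ is constant on $Q_\mu$ and $\int D^mv_\mu=0$.

For fixed $\lambda$ there are $O(2^{nd})$ such $\mu$. Only $O(2^{n(d-1)})$ of their cubes meet $\Gamma$, which lies in finitely many hyperplanes. So the squares of the factors multiplying $c_\lambda c_\mu$ sum over $\mu$ to $O(2^{-n})$. For fixed $\mu$ there are $O(1)$ such $\lambda$. By Cauchy–Schwarz, for $U,U'\subset\Lambda$,

$$\sum_{\lambda\in U,\ \mu\in U',\ \lambda\to_n\mu}|a(v_\lambda,v_\mu)|\lesssim2^{-n/2}c(U)c(U').\tag{5.4}$$

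In particular, $v_U=\sum_{\lambda\in U}v_\lambda$ converges unconditionally in $V$, with $|v_U|_m\lesssim c(U)$ and $v_\Lambda=v$.

**Step 3: positions of atoms.** Let $h$ be the continuous piecewise affine function with $h(z)=\max_{K\ni z}h_K$ at the vertices of $\mathcal T$. Then $h\eqsim h_K$ on $\omega_K$ and $|\nabla h|\lesssim1$. Since $\Omega$ is a Lipschitz domain, $h$ is Lipschitz on $\overline\Omega$, uniformly in $\mathcal T$.

Choose $x_\lambda\in Q_\lambda\cap\Omega$ and identify $\lambda$ with the point $(x_\lambda,t_\lambda)$, where

$$t_\lambda=h_\lambda+h(x_\lambda).$$

Partition the atoms whose cubes meet $\omega_K$ into classes. The class $\Lambda_0(K)$ contains those with $h_\lambda\le h_K$. For $n\ge1$, the class $\Lambda_n(K)$ contains those with $2^{n-1}h_K<h_\lambda\le2^nh_K$.

If $\lambda\to_n\mu$, then $|x_\lambda-x_\mu|\lesssim h_\lambda$, and so $t_\mu\lesssim t_\lambda\lesssim2^nt_\mu$. If $\lambda\in\Lambda_n(K)$, then $t_\lambda\eqsim h_\lambda+h_K\eqsim2^nh_K$ and $|x_\lambda-x_K|\lesssim t_\lambda$. Thus, for a constant $C_3>0$,

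$$\delta(\lambda,\mu)\le2^{n+C_3}\ \text{ if }\lambda\to_n\mu,\qquad\delta(\lambda,K)\le2^{n+C_3}\ \text{ if }\lambda\in\Lambda_n(K).\tag{5.5}$$

**Step 4: roughness of atoms.** For $U\subset\Lambda$ and $n\ge0$, we claim that

$$\sum_{K\in\mathcal T}\rho_K\big(v_{U\cap\Lambda_n(K)}\big)^2\lesssim2^{-n}c(U)^2 .\tag{5.6}$$

For $n=0$, Step 2 bounds each term by $Cc(U\cap\Lambda_0(K))^2$. By (5.5), (3.3) and (3.4), each $\lambda$ occurs for boundedly many $K$.

For $n\ge1$ we have $\#\Lambda_n(K)\lesssim1$, so it suffices to treat one atom $\lambda$. By (5.3),

$$\rho_K(v_\lambda)^2\lesssim c_\lambda^2h_\lambda^{-d}|\omega_K|,$$

with a further factor $4^{-n}$ if $\omega_K$ misses $\Gamma$. The patches with $\lambda\in\Lambda_n(K)$ have total volume $O(h_\lambda^d)$. Those meeting $\Gamma$ have total volume $O(2^{-n}h_\lambda^d)$. This proves (5.6).

**Step 5: choosing the cut.** Put $\Phi(X)=\log_2\min_{K\in\mathcal M}\delta(X,K)$. Then $\Phi=2$ on $\mathcal M$, and (3.3) gives

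$$|\Phi(X)-\Phi(Y)|\le\log_2\delta(X,Y).$$

Fix an integer $n_0\ge1$ and put $W=n_0+C_3$. For the $2^{n_0}$ thresholds $t=2+3Wi$, $0\le i<2^{n_0}$, the bands $\{\lambda:|\Phi(\lambda)-t|\le W\}$ are disjoint. Choose a threshold whose band $G$ satisfies $c(G)^2\le2^{-n_0}c(\Lambda)^2$. Define

$$U=\{\lambda:\Phi(\lambda)\le t\},\quad v'=v_U,\quad v''=v_{\Lambda\setminus U},\quad\mathcal S=\{K\in\mathcal T:\Phi(K)\le t\}.$$

Then $|v'|_m\lesssim|v|_m$ and $\mathcal M\subset\mathcal S\subset N_R(\mathcal M)$, with $\log_2R=2+3W2^{n_0}$.

Suppose that $\lambda\to_n\mu$, $n\le n_0$, and exactly one of $\lambda,\mu$ lies in $U$. Then both lie in $G$, by (5.5). Hence (5.4) gives

$$|a(v',v'')|\lesssim c(G)^2+2^{-n_0/2}c(\Lambda)^2 .$$

Similarly, let $n\le n_0$. Then $U\cap\Lambda_n(K)\subset G$ if $K\notin\mathcal S$, and $\Lambda_n(K)\setminus U\subset G$ if $K\in\mathcal S$. Summing the square roots of (5.6) over $n$ gives

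$$\rho(v';\mathcal T\setminus\mathcal S)+\rho(v'';\mathcal S)\lesssim c(G)+2^{-n_0/2}c(\Lambda).$$

The hidden constants do not depend on $n_0$. Choose $n_0$ large. ∎

## 6. Locality for perturbed Galerkin methods

Let $W_{\mathcal T}\subset V$ consist of the functions that are polynomials, of a fixed sufficiently high degree, on each simplex of the split of each element. Section 7 rewrites each of our methods in the following form, with constants uniform in $\mathcal T$.

**(H1)** There is a linear projection $I$ from $V$ onto a subspace $V_{\mathcal T}\subset W_{\mathcal T}$ with

$$h_K^{-m}\|Iv-\pi_K^pv\|_K\lesssim w^p(v;\omega_K).$$

**(H2)** The function $u_{\mathcal T}\in V_{\mathcal T}$ solves

$$a(u_{\mathcal T},v)+s(u_{\mathcal T},v)=(f,v)+g(v)\qquad(v\in V_{\mathcal T}).$$

The form $b=a+s$ is coercive on $V_{\mathcal T}$ in $|\cdot|_m$. The bilinear form $s$ and the linear form $g$ satisfy

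$$|s(v,v')|\lesssim\sum_K\beta(v;\omega_K)\beta(v';\omega_K),\qquad|g(v)|\lesssim\sum_K\mathrm{osc}_K\,\rho_K(v).$$

**(H3)** We have $\eta_{\mathcal T}(K)\lesssim\mathrm{res}_K+\beta(u_{\mathcal T};\omega_K)+\mathrm{osc}(\omega_K)$, where

$$\mathrm{res}_K=\sup\{a(u-u_{\mathcal T},\phi):\phi\in W_{\mathcal T},\ \operatorname{supp}\phi\subset\omega_K,\ |\phi|_m\le1\}.$$

**Proposition 6.** *Hypotheses (H1)–(H3) imply (3.5).*

*Proof.* Let $v\in V$ and $\psi=v-Iv$. By (H1), (3.1) and inverse estimates,

$$h_K^{i-m}|\psi|_{i,K}+h_K^{-1/2}\|D^{m-1}\psi\|_F\lesssim w^p(v;\omega_K),\qquad|\psi|_{m,K}\lesssim\rho_K(v),\tag{6.1}$$

for $i<m$ and each face $F$ of the split of $K$. We also have

$$\beta_K(Iu)\lesssim w(\omega_K).\tag{6.2}$$

Indeed, for each degree $l$ occurring in $\beta_K$,

$$\beta_K^l(Iu)\lesssim h_K^{-m}\|Iu-\pi_K^lu\|_K\lesssim w^p(u;\omega_K)+w_K^l(u).$$

**Step 1: consistency.** Let $v\in W_{\mathcal T}$ and $\sigma=\mathsf AD^mv$. On the split of $K$, inverse estimates give

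$$h_K\|\operatorname{div}_{\rm pw}\sigma\|_K+h_K^{1/2}\|[\sigma]\|_F\lesssim\rho_K(v).$$

Here we may subtract a constant from $\sigma$ if $\omega_K$ misses $\Gamma$. Since $D^{m-1}(u-Iu)\in H_0^1$, one piecewise integration by parts and (6.1) yield

$$|a(u-Iu,v)|\lesssim\sum_Kw(\omega_K)\rho_K(v).\tag{6.3}$$

Fix $R_0$ so that $N_{R_0}(\{K\})$ always contains three layers of elements around $K$. Put $\tilde w_K=w(N_{R_0}(\{K\}))$ and $z=u_{\mathcal T}-Iu$. For $v\in V_{\mathcal T}$,

$$b(z,v)=a(u-Iu,v)-s(Iu,v)+g(v).$$

By (5.1), (6.2) and (6.3),

$$|b(z,v)|\lesssim\sum_K\tilde w_K\,\rho_K(v).\tag{6.4}$$

Taking $v=z$ gives $|z|_m\lesssim E$, where $E=E(\mathcal T)$.

For $\phi$ as in (H3), we have $\int D^m\phi=0$, so $|a(z,\phi)|\lesssim\rho_K(z)$. Together with (6.2) and (6.3), this turns (H3) into

$$\eta_{\mathcal T}(K)\lesssim\tilde w_K+\rho_K(z).\tag{6.5}$$

**Step 2: localization.** We may assume that $\mathcal M\neq\emptyset$ and $\varepsilon\le1$. Lemma 5 gives a set $\mathcal S$ and a splitting $z=v'+v''$. Put $z'=Iv'$ and $z''=Iv''$.

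Since $Iz=z$, we have $z=z'+z''$ and $v'-z'=-(v''-z'')$. Apply (6.1) to $v'$ outside $\mathcal S$ and to $v''$ on $\mathcal S$. This gives

$$|v'-z'|_m\lesssim\rho(v';\mathcal T\setminus\mathcal S)+\rho(v'';\mathcal S)\lesssim\varepsilon E .$$

The discrete splitting therefore satisfies

$$|z'|_m+|z''|_m\lesssim E,\qquad|a(z'',z')|\lesssim\varepsilon E^2,\qquad\rho(z';\mathcal T\setminus\mathcal S)+\rho(z'';\mathcal S)\lesssim\varepsilon E .$$

Summing separately over $\mathcal S$ and its complement also gives

$$|s(z'',z')|\lesssim\sum_K\rho_K(z'')\rho_K(z')\lesssim\varepsilon E^2 .$$

By coercivity and (6.4),

$$|z'|_m^2\lesssim b(z,z')-b(z'',z')\lesssim\tilde w(\mathcal S)\,|z'|_m+\varepsilon E^2 .$$

Hence $|z'|_m\lesssim\tilde w(\mathcal S)+\sqrt\varepsilon E$. Finally, (6.5), (3.3) and (3.4) give

$$\eta_{\mathcal T}(\mathcal M)\lesssim\tilde w(\mathcal S)+|z'|_m+\rho(z'';\mathcal S)\lesssim w\big(N_{R_0R}(\mathcal M)\big)+\sqrt\varepsilon E .$$

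Renaming $\varepsilon$ and $R$ proves (3.5). ∎

## 7. The four methods

To prove Theorem 3, it remains to verify (H1)–(H3) and $E\lesssim\mathcal E\lesssim\eta$. For a broken polynomial $r$, put

$$\mathsf j_K^*(r)^2=h_K^{-1}\sum_{F\cap K\ne\emptyset}\|[D^{m-1}r]\|_F^2 .$$

For $v\in V$ we have $[D^{m-1}v]=0$. So (3.1) and inverse estimates give

$$h_K^{-m}\|r-\pi_K^lv\|_K\lesssim w_K^l(v)\ \text{ for all }K\quad\Longrightarrow\quad\mathsf j_K^*(r)\lesssim w^l(v;\omega_K).\tag{7.1}$$

### 7.1 Conforming liftings

**Second order.** Let $\mathcal A:\mathbb P_k(\mathcal T)\to S_0^k(\mathcal T)$ average the values at interior Lagrange nodes and set boundary values to zero. The standard estimate [KP] is

$$h_K^{-1}\|y-\mathcal Ay\|_K\lesssim\mathsf j_K^*(y).\tag{7.2}$$

As in [VZ], add face bubbles times polynomials to $\mathcal Ay$, so that its moments up to degree $k-1$ on interior faces equal those of $\{y\}$. Then add element bubbles times polynomials, so that its element moments up to degree $k$ equal those of $y$. Call the result $Jy$. By scaling, (7.2) also holds with $J$ in place of $\mathcal A$.

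**Fourth order.** Let $L:H^2(K)\to\mathbb P_k(K)$ be the projection that preserves vertex values, edge moments up to degree $k-2$ and element moments up to degree $k-3$. Integrating by parts twice on $K$, and once along its edges, gives

$$\int_KQ:D^2\psi=\int_{\partial K}(n_K\cdot Qn)\,\partial_n\psi\qquad\text{if }L\psi=0,\tag{7.3}$$

for symmetric $Q$ of degree $k-1$.

Put $\hat I_Kv=(Lv,\Pi_F^{k-1}\partial_nv)$, where $\Pi_F^{k-1}$ is the edgewise $L^2$ projection. These local maps define $\hat I:V\to\hat X_{\mathcal T}$. With $|(y,\mu)|_K=h_K^{-2}\|y\|_K+h_K^{-1/2}\|\mu\|_{\partial K}$, estimate (3.1) and the vertex bound give

$$|\hat I_K(v-\pi_K^lv)|_K\lesssim w_K^l(v).\tag{7.4}$$

**Lemma 7.** *There is a linear map $\hat J:\hat X_{\mathcal T}\times\mathbb P_{k+1}(\mathcal T)\to W_{\mathcal T}$ such that $v=\hat J(\hat y,r)$ satisfies*

$$\hat Iv=\hat y,\qquad h_K^{-2}\|v-r\|_K\lesssim|\hat y-\hat I_Kr|_K+\mathsf j_K^*(r).$$

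*Proof.* Consider the $C^1$ functions of piecewise degree $k+2$ on the split of $K$. By [DDPS], the following data can be prescribed independently: values and gradients at the vertices of $K$, edge moments up to degree $k-2$, and edge moments of the normal derivative up to degree $k-1$. The data on an edge determine the trace and the normal derivative there.

Enlarge this space by $b_K^2\mathbb P_{k-3}$, where $b_K$ is the cubic bubble. Then element moments up to degree $k-3$ can also be prescribed.

Prescribe $\hat I_Kv=\hat y|_K$. At an interior vertex, prescribe $\nabla v$ as the average of the values of $\nabla r$. At a boundary vertex, prescribe zero. Choose $v|_K$ with these data so that $\|v-r\|_K$ is minimal. This choice is linear, and $v\in H_0^2(\Omega)$.

Summing jumps around a vertex $z$ of $K$ gives $|\nabla(v-r|_K)(z)|\lesssim\mathsf j_K^*(r)$. The remaining data of $v-r$ are $\hat y-\hat I_Kr$. Scaling and compactness of the set of shape-regular triangle shapes give the bound. ∎

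### 7.2 Methods (A)–(C)

**(H1) and (H2) for (A).** Take $V_{\mathcal T}=X_{\mathcal T}$, $u_{\mathcal T}=y_{\mathcal T}$ and $s=g=0$. Let $Iv$ be the result of applying $\mathcal A$ to the broken polynomial $(\pi_K^kv)_K$. Then (H1) follows from (7.1) and (7.2), and (H2) is immediate.

**(H1) and (H2) for (B) and (C).** For (B), take $J$ from §7.1 and $P=\Pi^k$. For (C), take $P=L$ and $Jy=\hat J((y,\mu),y)$, where $\mu=\{\partial_ny\}$ on interior edges and $\mu=0$ on $\partial\Omega$. In both cases, for $y,y'\in X_{\mathcal T}$,

$$PJy=y,\qquad h_K^{-m}\|Jy-y\|_K+|Jy-y|_{m,K}\lesssim\mathsf j_K^*(y)\lesssim\mathsf j(y;\omega_K),\tag{7.5}$$

$$a_{\rm pw}(y',Jy-y)=-\sum_F\int_F\{\sigma_n(y')\}[\partial_n^{m-1}y].\tag{7.6}$$

Identity (7.6) follows from the prescribed moments, using integration by parts for (B) and (7.3) for (C).

By (3.1), (7.4) and (7.1), every $v\in V$ satisfies

$$h_K^{-m}\|Pv-\pi_K^kv\|_K\lesssim w_K^k(v),\qquad\mathsf j_K^*(Pv)\lesssim w^k(v;\omega_K).\tag{7.7}$$

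Put $V_{\mathcal T}=JX_{\mathcal T}$, $I=JP$ and $u_{\mathcal T}=Jy_{\mathcal T}$. Then (7.5) and (7.7) give (H1). For $v=Jy$, they also give

$$h_K^{-m}\|v-y\|_K+|v-y|_{m,K}\lesssim\beta_K(v),\qquad\mathsf j_K(y)\lesssim\beta(v;\omega_K).\tag{7.8}$$

With $v'=Jy'$, identity (7.6) yields

$$B(y,y')=a(v,v')-a_{\rm pw}(v-y,v'-y')+\mathrm{pen}(y,y').$$

Define $s(v,v')=B(y,y')-a(v,v')$ and

$$g(v)=(f,y-v)=(f-\Pi^{k-2m+1}f,\ y-v).$$

The bounds in (H2) follow from (7.8). Coercivity follows from (2.2) and (7.5).

**(H3).** We use the residual identity

$$(f,\psi)-a_{\rm pw}(y_{\mathcal T},\psi)=\sum_K(f-\mathcal Ly_{\mathcal T},\psi)_K-\sum_{F\not\subset\partial\Omega}\int_F[\sigma_n(y_{\mathcal T})]\,\partial_n^{m-1}\psi .\tag{7.9}$$

For $m=1$ it holds for all $\psi\in V$. For $m=2$ it holds if $\psi\in V$ vanishes on all edges. By (7.3), it also holds if $L\psi=0$.

The standard bubble-function argument (see [BGS] for $m=2$) applied to (7.9) gives

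$$h_K^m\|f-\mathcal Ly_{\mathcal T}\|_K+h_K^{1/2}\|[\sigma_n(y_{\mathcal T})]\|_{\partial K\setminus\partial\Omega}\lesssim\sup_\phi\big((f,\phi)-a_{\rm pw}(y_{\mathcal T},\phi)\big)+\mathrm{osc}(\omega_K),$$

with $\phi$ as in (H3). For $m=2$, the element test functions are polynomial multiples of $b_K^2$. The edge test functions are polynomial multiples of $\ell_Fb_F^2$ on the two triangles sharing $F$. Here $\ell_F$ is the signed distance to the line through $F$, and $b_F$ is the product of four affine functions defining the outer edges.

By (7.8), replacing $y_{\mathcal T}$ by $u_{\mathcal T}$ in the supremum costs $C\beta(u_{\mathcal T};\omega_K)$. The same quantity bounds $\mathsf j_K(y_{\mathcal T})$. This proves (H3).

**Reliability.** Write $\eta=\eta_{\mathcal T}(\mathcal T)$. We have $\mathrm{osc}(\mathcal T)\le\eta$. By (7.5),

$$\beta(u_{\mathcal T};\mathcal T)^2\le\sum_K|u_{\mathcal T}-y_{\mathcal T}|^2_{m,K}\lesssim\eta^2,$$

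which is trivial for (A). Put $v=u-u_{\mathcal T}$ and $\psi=v-Iv$. In case (C), $L\psi=0$. By (H2),

$$a(v,v)=\big((f,\psi)-a_{\rm pw}(y_{\mathcal T},\psi)\big)+a_{\rm pw}(y_{\mathcal T}-u_{\mathcal T},\psi)+s(u_{\mathcal T},Iv)-g(Iv).$$

By (7.9), (6.1) and (H2), each term is $\lesssim\eta|v|_m$. Hence $\mathcal E\lesssim\eta$. The bound $E\le\mathcal E$ holds by definition.

### 7.3 Method (D)

**The lifting.** By (2.3) and (7.3),

$$\mathsf H\hat I_Kv=\Pi^{k-1}D^2v .\tag{7.10}$$

We also have

$$|\hat y|_K\lesssim\|\mathsf H\hat y\|_K\quad\text{if }y\text{ vanishes at the vertices of }K.\tag{7.11}$$

To see this, use the Hellan–Herrmann–Johnson degrees of freedom as in [SH, Lemma 3.1]. They provide $Q$ orthogonal to $\mathbb P_{k-2}$ with $n_K\cdot Qn=\mu-\partial_ny$ and $\|Q\|_K\lesssim h_K^{1/2}\|\mu-\partial_ny\|_{\partial K}$. Testing (2.3) with this $Q$ bounds $h_K^{-1/2}\|\mu-\partial_ny\|_{\partial K}$ by $C\|\mathsf H\hat y\|_K$. Testing with $D^2y$ then bounds $|y|_{2,K}$. The vanishing vertex values give (7.11).

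Given $\hat y$, define $r\in\mathbb P_{k+1}(\mathcal T)$ elementwise as follows. Its Hessian is the $L^2(K)$ projection of $\mathsf H\hat y$ onto $D^2\mathbb P_{k+1}$, and $r=y$ at the vertices. Put $J\hat y=\hat J(\hat y,r)$.

A symmetric polynomial field with zero rot is a Hessian. Hence (7.10), (7.11) and equivalence of norms give

$$|\hat y-\hat I_Kr|_K\lesssim\|\mathsf H\hat y-D^2r\|_K\lesssim h_K\|\operatorname{rot}\mathsf H\hat y\|_K .$$

On every edge,

$$\int_F[\partial_tr]=0,\qquad\int_F[\partial_nr]=\int_F[\Pi_F^{k-1}\partial_nr-\mu],\qquad\partial_t[\nabla r]=[(D^2r)t].$$

Poincaré's inequality on $F$ therefore gives $\mathsf j_K^*(r)\lesssim\zeta(\hat y;\omega_K)$. By Lemma 7,

$$\|D^2J\hat y-\mathsf H\hat y\|_K\lesssim\zeta(\hat y;\omega_K).\tag{7.12}$$

Set $V_{\mathcal T}=J\hat X_{\mathcal T}$, $I=J\hat I$ and $u_{\mathcal T}=J\hat y_{\mathcal T}$. Since $\hat IJ$ is the identity, $I$ is a projection onto $V_{\mathcal T}$.

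**(H1).** Let $\hat y=\hat Iv$. By (7.10), $r-\pi_K^pv$ is the affine interpolant of $v-\pi_K^pv$. So $h_K^{-2}\|r-\pi_K^pv\|_K\lesssim w_K^p(v)$. Now (7.1), (7.4) and Lemma 7 give (H1).

**(H2).** Let $v=J\hat y$ and $v'=J\hat y'$. By (7.10), equation (2.4) has the form required in (H2), with

$$s(v,v')=\mathrm{stab}(\hat y,\hat y')-\big(\mathsf A(1-\Pi^{k-1})D^2v,(1-\Pi^{k-1})D^2v'\big),\qquad g(v)=(f,Lv-v).$$

For any $v\in V$ and $(y,\mu)=\hat Iv$, subtracting $\pi_K^kv$ and using (7.4) gives

$$h_K^{-1/2}\|\mu-\partial_ny\|_{\partial K}+h_K^{-2}\|v-Lv\|_K\lesssim\beta_K^k(v).\tag{7.13}$$

Also $\|(1-\Pi^{k-1})D^2v\|_K\le\beta_K^{k+1}(v)$. This proves the bound on $s$.

The bound on $g$ follows because $v-Lv$ is orthogonal to $\mathbb P_{k-3}(\mathcal T)$ and $\beta_K^k\le\rho_K$. The latter needs $k\ge2$.

Finally, (7.12) and inverse estimates give $|J\hat y|_2\lesssim\|\mathsf H\hat y\|$. This proves coercivity for every $C_0\ge0$.

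**(H3).** We have $\mathsf H_{\mathcal T}=\Pi^{k-1}D^2u_{\mathcal T}$, $\operatorname{rot}D^2\pi_K^pu_{\mathcal T}=0$ and $[(D^2u_{\mathcal T})t]=0$. Inverse estimates therefore give

$$\zeta_K(\hat y_{\mathcal T})\lesssim\beta^p(u_{\mathcal T};\omega_K).$$

Moreover, $\|(1-\Pi^{k-2})\mathsf H_{\mathcal T}\|_K\le\beta_K^k(u_{\mathcal T})$. This proves (H3).

**Reliability.** Averaged Taylor polynomials define $L^2$-bounded projections that commute with derivatives. Hence

$$\beta_K^l(v)\lesssim\|(1-\Pi^{l-2})D^2v\|_K\qquad(l\ge2).\tag{7.14}$$

With $v=u$ and the triangle inequality, this gives $E\lesssim\mathcal E$. With $v=u_{\mathcal T}$ and (7.12), it gives $\sum_K\tau_K\beta_K^k(u_{\mathcal T})^2\lesssim\eta^2$, where $\eta=\eta_{\mathcal T}(\mathcal T)$.

Now let $v=u-u_{\mathcal T}$ and test (2.4) with $\hat Iv$. Using (7.10), we obtain

$$a(v,v)=(f,v-Lv)+\mathrm{stab}(\hat y_{\mathcal T},\hat Iv)+\big(\mathsf A(\mathsf H_{\mathcal T}-D^2u_{\mathcal T}),D^2v\big).$$

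By (7.12), (7.13) and boundedness of $\tau_K$, each term is $\lesssim\eta|v|_2$. Thus $|v|_2\lesssim\eta$, and (7.12) gives $\mathcal E\lesssim\eta$.

This completes the proof of Theorem 3, and hence of Theorems 1 and 2. ∎
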